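\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate,booktabs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
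\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[$F_4$ and $E_6$ over non-prime fields as Galois groups]{Groups of type $F_4$ and $E_6$ over non-prime fields occur as Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Now that $M_{23}$ has been realized, every finite simple group not known to be a Galois group over $\Q$ is of Lie type. For the large exceptional types, earlier realizations have been over prime fields. We realize $F_4(p^2)$, $F_4(p^3)$, $E_6(p^2)$, $E_6(p^3)$, $E_6(p^4)$, $E_6(p^6)$, ${}^2E_6(p^2)$, and ${}^2E_6(p^3)$ by regular extensions of $\Q(t)$, for all large primes $p$ in explicit congruence classes. For the first three families, these primes have densities $7/8$, $8/9$, and $3/4$. The extensions come from the twisted cohomology of a quintic del Pezzo surface with ten conics removed. This is a degeneration of the local systems that Kr\"amer, Litt, and Maculan attach to cubic threefolds. We show that it keeps the full monodromy group $E_6$, contains a subfamily with monodromy group $F_4$, and descends to rational varieties over $\Q$.
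\end{abstract}

\maketitle

\section{Introduction}

\subsection{The inverse Galois problem for groups of Lie type}

Huang, Jackson, Lee, Poonen, Pries, and Zhang \cite{M23} proved that $M_{23}$ is a Galois group over $\Q$. All cyclic, alternating, and sporadic simple groups are therefore accounted for. As they point out, many groups of Lie type are still missing, above all those over non-prime fields. For the types $F_4$, $E_6$, $E_7$, and $E_8$, we know of no earlier realization over $\Q$ of a simple group over a non-prime field. This paper supplies such realizations for $F_4$ and $E_6$.

We write $F_4(q)$, $E_6(q)$, and ${}^2E_6(q)$ for the simple groups. The last comes from the quasi-split group over $\F_q$ that splits over $\F_{q^2}$.

\begin{theorem}\label{T:main}
There is a constant $p_0$ such that each group in Table~\ref{tab:groups} is a Galois group over $\Q$ for every prime $p>p_0$ satisfying the condition in its row.
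\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{c|l|c}
\toprule
group & condition on $p$ & density \\
\midrule
$F_4(p^2)$ & at least one of $2,3,5$ is a nonsquare modulo $p$ & $7/8$\\
$F_4(p^3)$ & $p\not\equiv\pm1 \pmod 7$ or $p\not\equiv\pm1\pmod 9$ & $8/9$\\
$E_6(p^2)$ & $p\not\equiv\pm1\pmod{16}$ & $3/4$\\
${}^2E_6(p^2)$ & $p\equiv\pm2\pmod 5$ & $1/2$\\
$E_6(p^3)$ & $p\equiv2,4\pmod 7$ & $1/3$\\
${}^2E_6(p^3)$ & $p\equiv3,5\pmod 7$ & $1/3$\\
$E_6(p^4)$ & $p\equiv\pm3\pmod 8$ or $p\equiv\pm2\pmod 5$ & $3/4$\\
$E_6(p^6)$ & $p\equiv\pm5,\pm11\pmod{28}$ & $1/3$\\
\bottomrule
\end{tabular}
\bigskip
\caption{Simple groups realized over $\Q$}
\label{tab:groups}
\end{table}

The theorem does not settle the inverse Galois problem for any Lie type. The method reaches only finitely many exponents, it says nothing about $E_7$ or $E_8$, and we do not compute $p_0$.

\subsection{Regular Galois extensions}

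Call a finite group \defi{regular over $\Q$} if it is the Galois group of an extension of $\Q(t)$ in which $\Q$ is algebraically closed. Hilbert irreducibility makes such a group a Galois group over $\Q$, so Theorem~\ref{T:main} follows from the next statement.

\begin{theorem}\label{T:regular}
Let $p$ be a sufficiently large prime. For $n$ as below, let $f\ge1$ be minimal with $p^f\equiv\pm1\pmod n$, and let $q=p^f$.
\begin{enumerate}[\upshape (a)]
\item If $n\in\{5,7,8,9,12\}$, then $F_4(q)$ is regular over $\Q$.
\item If $n\in\{5,7,8,16,20,28,40\}$, then $E_6(q)$ is regular over $\Q$ when $q\equiv1\pmod n$, and ${}^2E_6(q)$ is regular over $\Q$ when $q\equiv-1\pmod n$. The same holds for the simply connected versions of these groups.
\end{enumerate}
\end{theorem}

\begin{example}
For general $c_1,c_2,c_3$, the six lines $Y=c_1^{\pm1}Z$, $Z=c_2^{\pm1}X$, $X=c_3^{\pm1}Y$ in $\PP^2$ are tangent to a conic. Let $Q(X,Y,Z)=0$ be the pair of tangents to this conic through $(1:1:1)$. The groups $F_4(p^3)$ with $p\not\equiv\pm1\pmod7$ arise from the monodromy, in $c_1,c_2,c_3$, of the second cohomology of the rank~$1$ local system defined by
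\[
\Bigl(\frac{Y-c_1Z}{c_1Y-Z}\Bigr)^{1/7}\Bigl(\frac{Z-c_2X}{c_2Z-X}\Bigr)^{2/7}\Bigl(\frac{X-c_3Y}{c_3X-Y}\Bigr)^{3/7}\sqrt{Q(X,Y,Z)\,Q(YZ,ZX,XY)}.
\]
\end{example}

\subsection{Previous work}

The closest results are the following; see \cite{MM} for a broader account.
\begin{itemize}
\item Malle \cite{Malle} used rigidity to realize exceptional groups over prime fields $\F_p$, including groups of types $F_4$ and $E_6$, under congruence conditions on $p$. Yun \cite{Yun} realized $E_8(p)$ for large $p$, Guralnick and Malle \cite{GM} did so for $p\ge7$, and Guralnick, L\"ubeck, and Yu \cite{GLY} realized $F_4(p)$ for $p\ge5$.
\item Classical groups over non-prime fields have been obtained from braid actions, middle convolution, and cyclic covers of the line \cite{Voelklein,DR,Nesterov}. Letting the Galois group permute the branch points, as dictated by Fried's branch cycle argument \cite{Fried}, is standard there, and we use the same device.
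\item Khare, Larsen, and Savin \cite{KLS} used automorphic forms to realize groups $G_2(p^f)$ for infinitely many exponents $f$, which their method does not specify.
\item Compatible systems with monodromy group $E_6$ were constructed over imaginary quadratic fields in \cite{BCE}.
\item Kr\"amer \cite{Kraemer} found that the Fano surface of a smooth cubic threefold has Tannaka group $E_6$. Kr\"amer, Litt, and Maculan \cite{KLM} then showed that its cohomology, twisted by a character of sufficiently large order, has monodromy group $E_6$. Their local systems live on level covers of the moduli space of cubic threefolds.
\end{itemize}
The appearance of $E_6$ in this paper is entirely due to \cite{Kraemer,KLM}. What we add is a degeneration in which the level structure can be defined on a rational variety over $\Q$, together with the determination of its monodromy for characters of small order.

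\subsection{Outline of the proof}

\begin{enumerate}[\upshape 1.]
\item Four pairs of tangents to a conic determine a quintic del Pezzo surface with two marked fibers in each of its five conic bundles. Let $U$ be the complement of these ten fibers. Four roots of unity define a local system $L$ on $U$, and $V=\HH^2(U,L)$ has dimension $27$ (Section~\ref{S:conics}).
\item The surface $U$ embeds, up to homotopy, in the Fano surface of a smooth cubic threefold. This bounds the monodromy algebra of $V$ by $\fe_6$.
\item Merging two fibers produces a $6$-dimensional piece of $V$ that is the cohomology of a punctured line. This gives a subalgebra $\fsl_2\oplus\fsl_6$. Two different mergers force all of $\fe_6$ (Section~\ref{S:E6}).
\item On a subfamily fixed by a Cremona involution, $V$ has an invariant line, and the same method gives $\ff_4$ (Section~\ref{S:F4}).
\item Both families have twisted forms over $\Q$ with rational base on which $L$ is defined. Strong approximation determines the geometric $p$-adic monodromy group. It is a maximal compact subgroup, which forces the arithmetic monodromy group to equal it (Section~\ref{S:descent}).
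\end{enumerate}
No step relies on machine computation.

\subsection{Consequences}

\begin{corollary}
Let $G$ be one of the simple groups in Theorem~\ref{T:regular}.
\begin{enumerate}[\upshape (a)]
\item Every number field has an infinite linearly disjoint family of Galois extensions with group $G$.
\item The group of integral points of the corresponding simply connected group over the unramified extension of $\Z_p$ of degree $f$ is a Galois group over $\Q$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) holds for every group that is regular over $\Q$ \cite[Chapters~3--4]{SerreTopics}. Part (b) follows from Theorem~\ref{T:padic} and the version of Hilbert irreducibility for compact $p$-adic Lie groups \cite[\S10.6]{SerreMW}.
\end{proof}

\section{Twisted cohomology and monodromy}

Until Section~\ref{S:descent}, varieties and coefficients are complex.

\subsection{Monodromy algebras}

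Consider a topologically locally trivial family of varieties over a smooth connected base $B$. Let $L$ be a rank~$1$ local system of finite order on one fiber, whose isomorphism class is preserved by $\pi_1(B)$. Then $\pi_1(B)$ acts up to scalars on each cohomology group $W$ of $L$. The \defi{monodromy algebra} of $W$ is the Lie algebra of the Zariski closure of the image in $\PGL(W)$, viewed inside $\fsl(W)$. It does not change if $B$ is replaced by a smooth connected variety dominating it.

In all our examples, compactly supported cohomology maps isomorphically to ordinary cohomology. Hence, after a dominant base change, $W$ is a direct summand of the cohomology of a smooth projective family. Its monodromy algebra is then semisimple \cite[4.2.9]{Deligne}.

\begin{lemma}\label{L:Lie}
Let $\mm\subseteq\fsl(W)$ be semisimple. Let $\fs$ be a simple Lie algebra other than $\fsl_2$.
\begin{enumerate}[\upshape (a)]
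\item Let $N\in\mm$ be nonzero with $N^2=0$. Suppose that the centralizer of $N$ in $\mm$ induces, modulo scalars, an algebra containing $\fs$ on $\im N$ or on $\ker N/\im N$. Then $\mm$ has a subalgebra $\fsl_2\oplus\fs$ whose first factor contains $N$ and whose second factor induces the given copy of $\fs$.
\item Let $N_1,N_2\in\mm$ commute and be linearly independent. Suppose that each lies in the first factor of a subalgebra of $\mm$ isomorphic to $\fsl_2\oplus\fs$. Then both subalgebras are proper.
\item If $N\in\mm$ is nilpotent of rank $1$, then $\im N$ lies in a simple submodule $W'$ of multiplicity~$1$ and dimension at least $2$. The image of $\mm$ on $W'$ is $\fsl(W')$ or $\fsp(W')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Complete $N$ to an $\fsl_2$-triple in $\mm$. The centralizer of $N$ is the sum of the reductive centralizer of the triple and an ideal of positive weights. That ideal acts trivially on $\im N$ and on $\ker N/\im N$.

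(b) Otherwise both subalgebras equal $\mm$, which then has a unique ideal $\fsl_2$. Commuting elements of $\fsl_2$ are proportional.

(c) In a decomposition of $W$ into simple modules, $N$ is nonzero on exactly one summand. The last assertion is the classification of irreducible semisimple algebras normalized by a transvection \cite[Theorem~1.5]{Katz}.
\end{proof}

Call two projective representations of a group \defi{independent} if their joint monodromy algebra is the direct sum of the two individual ones.

\begin{lemma}\label{L:Goursat}
If two projective representations with simple monodromy algebras are not independent, then the joint algebra is the graph of an isomorphism that is equivariant for the whole group.
\end{lemma}

\begin{proof}
It is a graph by Goursat's lemma, and the whole group normalizes it.
\end{proof}

\subsection{Punctured lines}\label{S:lines}

Let $\Lambda$ be $\PP^1$ minus $m\ge4$ points. Let $L$ have finite order and nontrivial local monodromy at each puncture. Then $H=\HH^1(\Lambda,L)=\HH^1_c(\Lambda,L)$ has dimension $m-2$ and carries a nondegenerate invariant Hermitian form. We use the following standard facts from the theory of Deligne and Mostow \cite{DM}. (Depending on conventions, all eigenvalues below are to be inverted. This affects nothing.)
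\begin{enumerate}[\upshape (i)]
\item An arc joining two punctures gives a class in $H$, defined up to a scalar. Disjoint arcs are orthogonal. Arcs that meet exactly once, at an endpoint or transversally, are not orthogonal. A chain of arcs through all the punctures spans $H$.
\item The full twist about an arc $\alpha$ acts by a pseudo-reflection $v\mapsto v+c(v,\alpha)\alpha$ with $c\ne0$. Its determinant is the product of the local monodromies at the ends of $\alpha$. If that product is $1$, the twist is a transvection $1+N$, and $\ker N/\im N$ is the cohomology of the line with those two punctures filled in.
\item Suppose that a disk contains $r\le m-2$ punctures whose local monodromies have product $\lambda\ne1$. The arcs in the disk span a nondegenerate subspace of dimension $r-1$. The full twist of the disk acts by $\lambda$ on this subspace and trivially on its orthogonal complement.
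\end{enumerate}

\begin{lemma}\label{L:sl4}
Suppose that $m=6$ and that the local monodromies are $\xi,\xi^{-1},\eta,\eta^{-1},-1,-1$, with $\xi\ne1$ and $\eta\ne\pm1$. Then the monodromy algebra of $H$ over the moduli space $M_{0,6}$ is $\fsl_4$.
\end{lemma}

\begin{proof}
By (i) and (ii), the monodromy group is irreducible, is generated by pseudo-reflections, and contains a transvection. Let $W'$ be as in Lemma~\ref{L:Lie}(c). An element of the group either preserves $W'$ or moves it to a submodule meeting $W'$ in $0$. A pseudo-reflection fixes a nonzero vector of $W'$, so it preserves $W'$. Thus $W'=H$. Finally, a pseudo-reflection of determinant $-\eta\ne1$ does not normalize $\fsp_4$.
\end{proof}

\section{Ten conics on a quintic del Pezzo surface}\label{S:conics}

\subsection{Poncelet conics}

Let $\Delta\subset\PP^2$ be a smooth conic. Identify $\PP^2$ with $\Sym^2\Delta$ by sending a point to the contact points of the two tangents through it. A pencil of degree~$3$ divisors on $\Delta$ determines a conic in $\PP^2$, consisting of the degree~$2$ divisors contained in a member of the pencil. Call it a \defi{Poncelet conic}. The following is Cayley's classical criterion.

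\begin{lemma}\label{L:Cayley}
Let $M$ be a symmetric matrix defining the dual conic of $\Delta$. The conic with symmetric matrix $A$ is a Poncelet conic if and only if $(\tr MA)^2=4\tr\adj(MA)$.
\end{lemma}

\begin{proof}
The pencil spanned by cubics $g,h$ gives the conic $(g(x)h(y)-g(y)h(x))/(x-y)=0$. This formula is a linear isomorphism from the exterior square of the space of cubics to the space of conics. The Poncelet conics therefore form the Pl\"ucker quadric, which is invariant under the automorphisms of $\Delta$. The invariant quadratic forms in $A$ are spanned by $(\tr MA)^2$ and $\tr\adj(MA)$. A general pencil with a base point gives the union of a tangent line and a general line. Then $MA$ has eigenvalues $0,v,v$ with $v\ne0$, and this determines the equation.
\end{proof}

\subsection{Configurations}

A \defi{configuration} is a smooth conic $\Delta$ together with tangent lines $\ell_i^+,\ell_i^-$ for $1\le i\le4$. Let $z_i\in\Sym^2\Delta=\PP^2$ be the sum of the contact points of $\ell_i^+$ and $\ell_i^-$. If the two lines are distinct, $z_i$ is their intersection.

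If no three of the $z_i$ are collinear, their blowup $S$ is a quintic del Pezzo surface. It has five conic bundles $\pi_0,\dots,\pi_4\colon S\to\PP^1$. For $i\ge1$, the bundle $\pi_i$ is given by the lines through $z_i$, and $\pi_0$ is given by the conics through all four points. The fiber classes $f_i$ satisfy $f_i\cdot f_j=1$ for $i\ne j$ and $\sum f_i=-2K_S$. They form a basis of $\HH^2(S,\Q)$.

Call the configuration \defi{good} if no three $z_i$ are collinear and the following hold.
\begin{itemize}
\item Exactly two fibers of $\pi_0$ are Poncelet conics, and both are smooth. Let $D_0$ be their union.
\item For $i\ge1$, the fibers of $\pi_i$ given by $\ell_i^\pm$ are smooth. Let $D_i$ be their union.
\item No point of $S$ lies on three of $D_0,\dots,D_4$.
\end{itemize}
The good configurations form an open subset $\overline B$ of the smooth irreducible variety of all configurations. The divisors $Z_i=\{\ell_i^+=\ell_i^-\}$ have normal crossings. Let $B=\overline B-\bigcup Z_i$. Over $B$, the divisor $D=\bigcup D_i$ has simple normal crossings and ten components, so the surfaces $U=S-D$ form a locally trivial family. Over $Z_i$, let $\Lambda_i$ be the single fiber $D_i$, punctured where it meets the other $D_j$.

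\subsection{Coordinates}\label{S:coordinates}

Write $l=(l_1,l_2,l_3)$ for the line $l_1X+l_2Y+l_3Z=0$. Given $c_1,c_2,c_3\in\C^\times$, let $s_j=c_j+c_j^{-1}$ and
\[
\Delta^*(l)=l_1^2+l_2^2+l_3^2+s_1l_2l_3+s_2l_3l_1+s_3l_1l_2 .
\]
When this form is nondegenerate, it is the dual of a smooth conic $\Delta$ with the six tangents
\begin{equation}\label{E:lines}
\ell_1^\pm\colon Y=c_1^{\pm1}Z,\qquad \ell_2^\pm\colon Z=c_2^{\pm1}X,\qquad \ell_3^\pm\colon X=c_3^{\pm1}Y .
\end{equation}
The points $z_1,z_2,z_3$ are the coordinate vertices. Let $\iota$ be the Cremona involution $(X:Y:Z)\mapsto(X^{-1}:Y^{-1}:Z^{-1})$. It interchanges $\ell_j^+$ and $\ell_j^-$ for $j\le3$.

\begin{lemma}\label{L:Cremona}
The conic $l_1YZ+l_2ZX+l_3XY=0$ is a Poncelet conic if and only if $\Delta^*(l)=0$. Thus $D_0$ is the image under $\iota$ of the pair of tangents through $\iota(z_4)$.
\end{lemma}

\begin{proof}
Take
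\[
M=\begin{pmatrix}2&s_3&s_2\\ s_3&2&s_1\\ s_2&s_1&2\end{pmatrix},\qquad
A=\begin{pmatrix}0&l_3&l_2\\ l_3&0&l_1\\ l_2&l_1&0\end{pmatrix}.
\]
Then $\tr MA=2\sum s_jl_j$ and $\tr\adj(MA)=(\sum s_jl_j)^2-4\Delta^*(l)$. Apply Lemma~\ref{L:Cayley}.
\end{proof}

Suppose that $c_1=-1$. Then $D_1$ is the line $\{(x:1:-1)\}$. In the coordinate $y=(x-1)/(x+1)$, the involution $\iota$ acts on it by $y\mapsto-y$. The divisors $D_3$ and $D_2$ meet it at $y=\pm a$ and $y=\pm b$, respectively, where
\begin{equation}\label{E:ab}
a=\frac{c_3-1}{c_3+1},\qquad b=\frac{c_2+1}{c_2-1}.
\end{equation}
Suppose also that $z_4=(1:1:1)$. The line joining $z_4$ to the point $y$ is $l=(y-1,1,-y)$. So $D_4$ meets $D_1$ at the roots $y_1,y_2$ of
\begin{equation}\label{E:quadratic}
(2-s_2)y^2+(s_2+s_3)y+(2-s_3)=0,
\end{equation}
and $D_0=\iota(D_4)$ meets $D_1$ at $-y_1,-y_2$.

\begin{lemma}\label{L:corner}
The configuration with $c_1=c_2=c_3=-1$ and $z_4=(1:1:1)$ is good. It lies on $Z_1\cap Z_2\cap Z_3$ and not on $Z_4$.
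\end{lemma}

\begin{proof}
The form $\Delta^*$ is nondegenerate. The tangents through $z_4$ are $(1,\omega,\omega^2)$ for the two primitive cube roots of unity $\omega$. All the fibers concerned are visibly smooth. The divisors $D_2,D_3,D_4,D_0$ meet $D_1$ at the distinct points $y=\infty$, $0$, $e^{\pm\pi i/3}$, $-e^{\pm\pi i/3}$. Hence no triple point lies on $D_1$. By symmetry none lies on $D_2$ or $D_3$, so there is none.
\end{proof}

\begin{lemma}\label{L:dominant}
Let $i,j\in\{1,2,3\}$ be distinct. As the configuration ranges over $Z_i\cap Z_j$, the six points cut out on $D_i$ by the divisors $D_m$ with $m\ne i,j$ range over a dense subset of $M_{0,6}$.
\end{lemma}

\begin{proof}
By symmetry, take $(i,j)=(1,2)$. First restrict to $Z_3$, by taking $c_1=c_2=c_3=-1$ and a general $z_4=(X:Y:Z)$ with $X+Y=1$. The second tangent through $(x:1:-1)$ is $(4,(x-1)^2,(x+1)^2)$. Use the coordinate $u=2/(x+1)$ on $D_1$, so that $D_3$ meets $D_1$ at $u=\infty$. By Lemma~\ref{L:Cremona}, the points on $D_4$ and $D_0$ are given by
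\[
Xu^2+Y(1-u)^2+Z=0,\qquad X^{-1}(2-u)^2+Y^{-1}(1-u)^2+Z^{-1}=0 .
\]
These equations can be rewritten as
\[
(u-Y)^2=-(XY+Z),\qquad (u-Y-1)^2=-XY(1+Z^{-1}).
\]
The right sides are algebraically independent, so the five points dominate $M_{0,5}$. Hence the closure of the image of $Z_1\cap Z_2$ in $\overline M_{0,6}$ contains the boundary divisor where the two points of $D_3$ collide. They do not collide at a general point of $Z_1\cap Z_2$, so the image is dense.
\end{proof}

\subsection{A local system of rank 27}

Fix roots of unity $\chi_1,\dots,\chi_4$ different from $1$, and set $\chi_0=-1$. For a configuration in $B$, let $L_i$ be the rank~$1$ local system on $\PP^1-\pi_i(D_i)$ with local monodromies $\chi_i^{\pm1}$. For $i\ge1$, the signs match those of $\ell_i^\pm$. Define
\[
L=\bigotimes_{i=0}^4\pi_i^*L_i,\qquad V=V(\chi)=\HH^2(U,L).
\]

\begin{lemma}\label{L:27}
We have $\HH^*_c(U,L)\simeq\HH^*(U,L)=V$, and $\dim V=27$.
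\end{lemma}

\begin{proof}
The monodromy of $L$ around each component of $D$ is nontrivial, which gives the first isomorphism. The divisor $D\sim-4K_S$ is ample, so $U$ is affine and the cohomology lies in degree $2$. The ten components of $D$ cross in $40$ points, so $U$ has Euler characteristic $7-20+40=27$.
\end{proof}

\begin{proposition}\label{P:merge}
Up to a scalar, the monodromy of $V$ around $Z_i$ is $1+N_i$, where $N_i^2=0$ and $N_i$ has rank $6$. Along $Z_i-\bigcup_{j\ne i}Z_j$, the projective local system $\im N_i$ is isomorphic to $H_i=\HH^1(\Lambda_i,L')$, where $L'=\bigotimes_{j\ne i}\pi_j^*L_j$.
\end{proposition}

\begin{proof}
Work near a point of $Z_i$ lying on no other $Z_j$. Let $\delta\subset\PP^1$ be a small open disk containing the two merging points of $\pi_i(D_i)$, and let $\delta^\circ$ be $\delta$ minus these points. By goodness, $T=U\cap\pi_i^{-1}(\delta)$ is a product $\delta^\circ\times\Lambda_i$, on which $L=L_i\boxtimes L'$. The monodromy is the identity outside $T$. On $T$ it is a positive power of the full twist of $\delta^\circ$. Its difference from the identity on $V$ is therefore the composite
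\[
\HH^2(U,L)\longrightarrow\HH^1(\delta^\circ,L_i)\otimes H_i\longrightarrow\HH^1_c(\delta^\circ,L_i)\otimes H_i\stackrel{e}\longrightarrow\HH^2_c(U,L).
\]
The middle map comes from the variation between two $1$-dimensional spaces. It is an isomorphism by fact (ii) of Section~\ref{S:lines}. The natural map $\HH^1_c(\delta^\circ,L_i)\to\HH^1(\delta^\circ,L_i)$ factors through $\HH^1(\PP^1-\pi_i(D_i),L_i)=0$, so $N_i^2=0$. The first map is dual to the map $e$ for $L^{-1}$. It remains to prove that $e$ is injective.

The kernel of $e$ is a quotient of $\HH^1_c(U-T,L)$. Let $U'=S-\bigcup_{j\ne i}D_j$ and $T'=U'\cap\pi_i^{-1}(\delta)=\delta\times\Lambda_i$. Then $U-T=U'-T'$, and $L\simeq L'$ there. There is an exact sequence
\[
\HH^1_c(U',L')\longrightarrow\HH^1_c(U'-T',L')\longrightarrow\HH^2_c(T',L').
\]
The class $\sum_{j\ne i}f_j=-2K_S-f_i$ is positive on all ten lines of $S$, hence ample. So $U'$ is affine, and the left term vanishes. The right term is $\HH^2_c(\delta)\otimes\HH^0_c(\Lambda_i,L')=0$.
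\end{proof}

\begin{corollary}\label{C:commute}
Near the configuration of Lemma~\ref{L:corner}, the operators $N_1$ and $N_2$ commute and are linearly independent.
\end{corollary}

\begin{proof}
They commute because the $Z_i$ have normal crossings. On $\im N_1\simeq H_1$, the operator $N_1$ vanishes, while $1+N_2$ is a transvection by fact (ii).
\end{proof}

\section{The group \texorpdfstring{$E_6$}{E6}}\label{S:E6}

Let $\mm\subseteq\fsl(V)$ be the monodromy algebra of $V$ over $B$.

\subsection{An upper bound from cubic threefolds}

We need two results on the Fano surface $\calF$ of lines on a smooth cubic threefold.

\begin{theorem}[{\cite[Main theorem]{KLM}, building on \cite{Kraemer}}]\label{T:KLM}
There is an $n_0$ with the following property. Let $\mathbb L$ be a rank~$1$ local system of finite order at least $n_0$ on $\calF$. Then $\HH^2(\calF,\mathbb L)$ has dimension $27$. Its monodromy algebra, over a finite cover of the space of smooth cubic threefolds to which $\mathbb L$ extends, is $\fe_6$ acting irreducibly.
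\end{theorem}

The second result concerns a cubic with one node. Let $C$ be an integral curve of bidegree $(3,3)$ on a smooth quadric in $\PP^3$, with equations $g_2=g_3=0$ of degrees $2$ and $3$. Let $U(C)$ be the variety of effective Cartier divisors of degree $2$ on $C$ that lie on no line of the quadric. These surfaces form a smooth family as $C$ varies.

\begin{theorem}[{\cite[\S\S7--9]{CG}}]\label{T:CG}
Suppose that $C$ is smooth.
\begin{enumerate}[\upshape (a)]
\item The cubic threefold $wg_2+g_3=0$ has a single node. Projection from the node identifies the lines that avoid it with $U(C)$. The family of Fano schemes of all cubics is smooth at these lines.
\item The complement of $U(C)$ in $\Sym^2C$ consists of two disjoint curves. The Fano surface $\calF$ of a nearby smooth cubic is obtained by deleting tubular neighborhoods of these curves and gluing the two boundaries. It has $b_1(\calF)=10$.
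\end{enumerate}
\end{theorem}

\begin{lemma}\label{L:nodal}
For a general configuration, $U\simeq U(C)$ for a rational curve $C$ of bidegree $(3,3)$ with four nodes. The branches of the $i$th node correspond to $\ell_i^\pm$.
\end{lemma}

\begin{proof}
The two Poncelet conics are smooth, so their pencils have no base points and define degree~$3$ maps $\phi,\psi\colon\Delta\to\PP^1$. The map $(\phi,\psi)$ contracts a degree~$2$ divisor exactly when that divisor lies on both conics, that is, when it is one of the $z_i$. So the map is birational onto a curve $C$ of bidegree $(3,3)$ with four singular points, each having two branches. They are nodes because the arithmetic genus is $4$.

Divisors on the smooth locus of $C$ correspond to the points of $\Sym^2\Delta$ off the eight lines. The remaining Cartier divisors of degree $2$ are the tangent directions at a node other than those of its branches. These correspond to the points of the exceptional curve over $z_i$ that are not on $D_i$. Thus $S-(D_1\cup\dots\cup D_4)$ is the variety of all effective Cartier divisors of degree $2$. Those on a line of the quadric form $D_0$.
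\end{proof}

\begin{proposition}\label{P:upper}
The algebra $\mm$ is contained in a copy of $\fe_6$ acting irreducibly on $V$.
\end{proposition}

\begin{proof}
Let $U_0\subset U$ be the compact deformation retract obtained by deleting a regular neighborhood of $D$. Deform $C$ to a nearby smooth curve $C'$, and then deform the cubic of $C'$ to a nearby smooth cubic. A compact subset of a fiber of a submersion can be carried to all nearby fibers. We obtain embeddings $U_0\to U(C')$ and $U_0\to\calF$ that are open on the interior of $U_0$.

We claim that $\HH_1(U,\Q)\to\HH_1(\calF,\Q)$ is injective. Let $\gamma_i$ be a loop around one component of $D_i$. Since the $f_i$ form a basis of $\HH^2(S,\Q)$, the loop around the other component is $-\gamma_i$ in $\HH_1(U,\Q)$, and $\gamma_0,\dots,\gamma_4$ span this space. In
\[
\HH_1(\Sym^2C',\Q)=\HH_1(C',\Q)\simeq\Q^8,
\]
the loops $\gamma_1,\dots,\gamma_4$ become the vanishing cycles of the four nodes. These are independent because $C$ is irreducible. The kernel of $\HH_1(U(C'),\Q)\to\Q^8$ is spanned by $\gamma_0$. By Theorem~\ref{T:CG}(b), the image of $\HH_1(U(C'),\Q)$ in $\HH_1(\calF,\Q)$ has dimension $9$. So $\HH_1(U(C'),\Q)$ injects, and $\gamma_0$ is nonzero in it. The claim follows.

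The character defining $L$ factors through $\prod_i\HH_1(\PP^1-\pi_i(D_i),\Z)=\Z^5$, so it kills torsion. By the claim, $L|_{U_0}$ extends to a local system $\mathbb L$ of finite order on $\calF$. Since $b_1(\calF)>5$, we may choose $\mathbb L$ of order at least $n_0$. The isomorphism of Lemma~\ref{L:27} factors as
\[
\HH^2_c(U,L)\longrightarrow\HH^2(\calF,\mathbb L)\longrightarrow\HH^2(U,L),
\]
and all three spaces have dimension $27$. Hence $V\simeq\HH^2(\calF,\mathbb L)$.

Finally, the choices of $\phi,\psi,g_3$ are parametrized by a variety dominating $B$. Take a finite wedge of loops generating its fundamental group. By compactness, and because discriminants have real codimension $2$, both deformations can be made continuously over this wedge. We obtain a bundle of Fano surfaces of smooth cubics containing the bundle of the $U_0$. The loops that preserve $\mathbb L$ form a subgroup of finite index, and the isomorphism $V\simeq\HH^2(\calF,\mathbb L)$ is projectively equivariant for it. Apply Theorem~\ref{T:KLM}.
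\end{proof}

\subsection{Determination of the monodromy algebra}

\begin{theorem}\label{T:E6}
If some $\chi_i$ differs from $-1$, then $\mm=\fe_6$.
\end{theorem}

\begin{proof}
Renumber so that $\chi_4\ne-1$, and take a base point near the configuration of Lemma~\ref{L:corner}.

We first show that the monodromy algebra $\mm_1$ of $H_1$ along $Z_1$ is $\fsl_6$. The monodromies around $Z_2$ and $Z_3$ are commuting transvections $1+N_2'$ and $1+N_3'$. Along $Z_1\cap Z_2$, the space $\ker N_2'/\im N_2'$ is the cohomology of a line with local monodromies $\chi_3^{\pm1},\chi_4^{\pm1},-1,-1$. By Lemmas \ref{L:sl4} and~\ref{L:dominant}, its monodromy algebra is $\fsl_4$. Loops in a punctured tubular neighborhood of a divisor commute with the loop around it. So Lemma~\ref{L:Lie}(a) gives $\fsl_2\oplus\fsl_4\subseteq\mm_1$, with $N_2'$ in the first factor. The same argument applies to $N_3'$. Also $N_3'$ is nonzero on $\ker N_2'/\im N_2'$, so it is not proportional to $N_2'$. By Lemma~\ref{L:Lie}(b), $\mm_1$ strictly contains $\fsl_2\oplus\fsl_4$. A semisimple subalgebra of $\fsl_6$ with this property contains both off-diagonal blocks, so $\mm_1=\fsl_6$.

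Now Proposition~\ref{P:merge} and Lemma~\ref{L:Lie}(a) give $\fsl_2\oplus\fsl_6\subseteq\mm$, with $N_1$ in the first factor. The same holds for $N_2$. By Corollary~\ref{C:commute} and Lemma~\ref{L:Lie}(b), the inclusion is strict. The subalgebra $\fsl_2\oplus\fsl_6$ of $\fe_6$ has full rank, and it is maximal because its complement $\C^2\otimes\bigwedge^3\C^6$ is irreducible. Proposition~\ref{P:upper} finishes the proof.
\end{proof}

\subsection{Galois conjugate local systems}

Let $k=\Q(\chi_1,\dots,\chi_4)$, and let $k^+$ be its maximal real subfield.

\begin{proposition}\label{P:indepE6}
Assume that some $\chi_i\ne-1$. If $\sigma,\tau\colon k\to\C$ differ on $k^+$, then $V(\sigma\chi)$ and $V(\tau\chi)$ are independent.
\end{proposition}

\begin{proof}
Suppose that they are not, and again let $\chi_4\ne-1$. By Lemma~\ref{L:Goursat}, $V(\sigma\chi)$ is projectively isomorphic to $V(\tau\chi)$ or to its dual $V(\bar\tau\chi)$. Replacing $\tau$ by $\bar\tau$ if necessary, assume the former. The isomorphism respects $N_1$ and $N_2'$. So it identifies the two $4$-dimensional projective local systems along $Z_1\cap Z_2$. By Lemmas \ref{L:dominant} and~\ref{L:Goursat}, it is equivariant for all of $\pi_1(M_{0,6})$.

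In dimension $4$, the determinant of a pseudo-reflection is determined by its projective class. Twisting a point of $D_j$ about a point of $D_0$ gives determinant $-\chi_j$. Hence $\sigma\chi_j=\tau\chi_j$ for $j=3,4$. The strata $Z_1\cap Z_3$ and $Z_2\cap Z_3$ give the same for $j=2$ and $j=1$. Thus $\sigma=\tau$, a contradiction.
\end{proof}

\section{The group \texorpdfstring{$F_4$}{F4}}\label{S:F4}

Let $B'\subset B$ be the family of configurations \eqref{E:lines} with $z_4=(1:1:1)$. It is nonempty by Lemma~\ref{L:corner}. Its parameters are $c_1,c_2,c_3$ and an ordering of $\ell_4^\pm$. In this section $\chi_4=-1$, so that ordering does not affect $L$. The triple $(\chi_1,\chi_2,\chi_3)$ is one of
\begin{equation}\label{E:triples}
(\zeta_5,\zeta_5^2,-1),\quad(\zeta_8,\zeta_8^3,-1),\quad(\zeta_{12},\zeta_{12}^5,-1),\quad(\zeta_7,\zeta_7^2,\zeta_7^3),\quad(\zeta_9,\zeta_9^2,\zeta_9^4),
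\end{equation}
where $\zeta_n$ is any primitive $n$th root of unity. For each $j\in\{1,2\}$, one of the two numbers $-\chi_j\chi_3^{\pm1}$ has order $5$, $8$, $12$, $14$, or $18$, respectively. Let $\mm'\subseteq\mm=\fe_6$ be the monodromy algebra of $V$ over $B'$.

\subsection{An invariant line}

\begin{lemma}\label{L:invariant}
The algebra $\mm'$ annihilates a nonzero vector of $V$.
\end{lemma}

\begin{proof}
Let $R\subset S$ be the exceptional curve over $z_4$. The differential of $\iota$ at $z_4$ is $-1$, so $\iota$ fixes $R$ pointwise. Hence $R$ meets $D$ in two points, at each of which a component of $D_4$ crosses a component of $D_0=\iota(D_4)$. Blow up these two points, and let $\widetilde U$ be the complement of the strict transform of $D$.

The monodromy of $L$ around each new exceptional curve is $(-1)^2=1$, so $L$ extends to $\widetilde U$. The set $\widetilde U-U$ consists of two copies of $\C^\times$ on which $L$ is nontrivial, so $\HH^2_c(\widetilde U,L)=V$. The strict transform of $R$ is a copy of $\PP^1$ inside $\widetilde U$ with self-intersection $-3$. It defines classes for $L$ and for $L^{-1}$ that pair nontrivially. Its class thus spans a line in $V$ preserved by monodromy, and $\mm'$ is semisimple.
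\end{proof}

\subsection{Monodromy along the boundary}

\begin{lemma}\label{L:sp6}
Along the boundary divisor $c_1=-1$ of $B'$, the monodromy algebra of $H_1$ is $\fsp_6$. Some loop acts, up to a scalar, with eigenvalues $\lambda,\lambda,1,1,\lambda^{-1},\lambda^{-1}$, where $\lambda=-\chi_2\chi_3^{\pm1}$ has order $5$, $8$, $12$, $14$, or $18$. The same holds with the indices $1$ and $2$ interchanged.
\end{lemma}

\begin{proof}
By Section~\ref{S:coordinates}, the punctures of $\Lambda_1$ are $\pm a,\pm b,\pm y_1,\pm y_2$. The local monodromies are $\chi_3^{\pm1}$ at the first pair, $\chi_2^{\pm1}$ at the second in some order, and $-1$ at the rest. The map $y\mapsto-y$ inverts all of them, so $H_1$ is projectively self-dual.

Substituting \eqref{E:ab} turns \eqref{E:quadratic} into
\[
(1-a^2)y^2-(b^2-a^2)y+a^2(b^2-1)=0 .
\]
Hence $b^2+y_1y_2=y_1+y_2$ and $a^2+y_1y_2=a^2(y_1+y_2)$. So $(a:b:y_1:y_2)$ lies on the irreducible surface
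\[
(b^2+y_1y_2)(a^2+y_1y_2)=a^2(y_1+y_2)^2 .
\]
The boundary divisor maps birationally to this surface, since the first of the two relations recovers the scaling. We may therefore compute with loops in the smooth locus of the surface along which the punctures stay distinct. The surface is preserved by changing the sign of $a$ or $b$, so we may assume that the local monodromies at $a,y_1,b$ have product $\lambda$.

Restrict to the curve $y_1=1$, $y_2=-2$, on which $b^2=(4-3a^2)/(2-a^2)$. As $a$ increases from $0$ to $2/\sqrt3$, the positive root $b$ decreases from $\sqrt2$ to $0$. Punctures collide only at $a=0$, at $a=b=1$, and at $b=0$. Near the middle collision, $b-1\sim-2(a-1)$. Take a base point with $0<a<1<b<2$, and let $\delta$ be a disk containing just the punctures $a,1,b$. The three collisions give the following monodromy operators.
\begin{itemize}
\item At $a=0$, we get a transvection along the segment $\alpha=[-a,a]$.
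\item At $a=1$, we get the product $g$ of the full twists of $\delta$ and $-\delta$. By fact (iii), $g$ has the stated eigenvalues. Its eigenspaces for $\lambda^{\pm1}$ are spanned by the arcs in $\pm\delta$.
\item At $b=0$, reached by passing $a=1$ along a small half circle, we get a transvection along an arc $\beta$ from $-b$ to $b$. The half circle rotates the punctures in $\pm\delta$ by a half turn. So $\beta$ can be drawn in an S shape that meets the real axis only at $-b$, $0$, and $b$.
\end{itemize}

Let $W'$ be the simple submodule containing $\alpha$ given by Lemma~\ref{L:Lie}(c). The arcs $\alpha$ and $\beta$ cross once, so $\beta\in W'$. If $gW'\ne W'$, then $g$ cyclically permutes $r$ independent submodules with $r\in\{2,3\}$. Then $\{1,\lambda,\lambda^{-1}\}$ contains a coset of the $r$th roots of unity, which is impossible since $\lambda$ has order greater than $4$. So $gW'=W'$, and $W'$ contains the components of $\alpha$ and $\beta$ in each eigenspace of $g$.

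The arc $[a,1]$ pairs nontrivially with $\alpha$ and trivially with $\beta$. For $[1,b]$ the opposite holds. The same is true of the mirror images of these arcs. Hence $W'$ contains the eigenspaces for $\lambda$ and $\lambda^{-1}$. An arc from $-2$ to $2$ that avoids $\pm\delta$ and crosses $\alpha$ once shows that $\alpha$ has a nonzero component fixed by $g$. Thus $\dim W'\ge5$. Since $H_1$ is self-dual, so is $W'$. By Lemma~\ref{L:Lie}(c), the algebra acts on $W'$ as $\fsp(W')$, and so $W'=H_1$.

The last assertion follows by permuting coordinates.
\end{proof}

\subsection{Determination of the monodromy algebra}

\begin{theorem}\label{T:F4}
We have $\mm'=\ff_4$. If $\sigma,\tau\colon k\to\C$ differ on $k^+$, then $V(\sigma\chi)$ and $V(\tau\chi)$ are independent over $B'$.
\end{theorem}

\begin{proof}
The monodromy around $c_j=-1$ is a positive power of $1+N_j$. A nilpotent element of $\fe_6$ of rank $6$ on $V$ is a root element, so the centralizer in $\fe_6$ of an $\fsl_2$-triple through $N_1$ is $\fsl_6$. Lemmas \ref{L:sp6} and~\ref{L:Lie}(a) show that $\mm'$ contains a subalgebra $\fsl_2\oplus\fsp_6$ of this $\fsl_2\oplus\fsl_6$. The invariants of $\fsl_2\oplus\fsp_6$ in $V$ form a single line. Its stabilizer in $\fe_6$ is
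\[
\ff_4=\fsl_2\oplus\fsp_6\oplus(\C^2\otimes\C^{14}),
\]
where the last summand is irreducible. By Lemma~\ref{L:invariant}, $\mm'$ is $\fsl_2\oplus\fsp_6$ or $\ff_4$. The same reasoning applies to $N_2$, so Corollary~\ref{C:commute} and Lemma~\ref{L:Lie}(b) exclude the first possibility.

Suppose that $V(\sigma\chi)$ and $V(\tau\chi)$ are not independent. By Lemma~\ref{L:Goursat}, their $26$-dimensional summands are projectively isomorphic, and hence so are the two spaces $\im N_1$. The eigenvalues in Lemma~\ref{L:sp6} then show that $\sigma$ and $\tau$ agree on $(1+\lambda+\lambda^{-1})^2$. This number is irrational for each of the five possible orders of $\lambda$. Since $[k^+:\Q]$ is $2$ or $3$, it generates $k^+$, a contradiction.
\end{proof}

\section{Descent to \texorpdfstring{$\Q$}{Q}}\label{S:descent}

Fix $n$ as in part (a) or (b) of Theorem~\ref{T:regular}. We call these the $F_4$ case and the $E_6$ case. Let $k=\Q(\zeta_n)\subset\C$, and let $\mu(k)$ be its group of roots of unity. The field $k$ serves as a field of coefficients, on which Galois groups act trivially. Write $\GG_K$ for the absolute Galois group of a field $K$.

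\subsection{Twisted families}

Local monodromies of a character with values in $\mu(k)$ lie in the $\GG_\Q$-module $\mathcal X=\Hom(\widehat\Z(1),\mu(k))$. Evaluation at the counterclockwise generator identifies $\mathcal X$ with $\mu(k)$ as a group. The Galois orbits are the sets of elements of a given order.

For $m\ge3$, let $[m]$ be the orbit of elements of order $m$, with inversion as an involution. Let $[2]$ be a set of two Galois-fixed points, interchanged by the involution and both mapping to $-1\in\mathcal X$. Let $I$ be the disjoint union given in Table~\ref{tab:I}. It is a $\GG_\Q$-set with a free involution and an equivariant map to $\mathcal X$.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|l}
\toprule
case & $|I|$ & $I$, for the values of $n$ in increasing order\\
\midrule
$F_4$ & $6$ & $[5]\sqcup[2]$,\quad $[7]$,\quad $[8]\sqcup[2]$,\quad $[9]$,\quad $[12]\sqcup[2]$\\
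$E_6$ & $8$ & $[5]\sqcup[5]$,\quad $[7]\sqcup[2]$,\quad $[8]\sqcup[8]$,\quad $[16]$,\quad $[20]$,\quad $[4]\sqcup[7]$,\quad $[5]\sqcup[8]$\\
\bottomrule
\end{tabular}
\bigskip
\caption{Galois sets indexing the tangent lines}
\label{tab:I}
\end{table}

In the $E_6$ case, fix a conic $\Delta\simeq\PP^1_\Q$, and index the eight lines $\ell_i^\pm$ by $I$, with the involution changing the sign. The parameter space is a product of Weil restrictions of $\PP^1$, so it is rational over $\Q$. All smooth conics over $\C$ are projectively equivalent, so fixing $\Delta$ does not change the monodromy algebras.

In the $F_4$ case, index the coordinates of $\PP^2$ by the three pairs in $I$. This twisted plane is isomorphic to $\PP^2_\Q$, and both $(1:1:1)$ and $\iota$ are defined over $\Q$. Index the six lines \eqref{E:lines} by $I$. That is, assign to each element of $I$ a line through the corresponding vertex, in such a way that the involution acts by $\iota$. These lines determine $\Delta$, $D_4$, and $D_0$. The parameter space is a product of Weil restrictions of genus~$0$ curves. Each of these curves has a rational point, given by the line through $(1:1:1)$. So this space too is rational over $\Q$.

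In both cases, let $K\simeq\Q(t_1,\dots,t_d)$ be the function field of the parameter space. Over $\C$ we recover the family of Section~\ref{S:E6} or Section~\ref{S:F4}, with $\chi$ given by $I\to\mathcal X$ and $\Q(\chi_1,\dots,\chi_4)=k$.

The generic surface $U_K$ is open in a blowup of $\PP^2_K$, so it has a $K$-point $u$. The character $\pi_1(U_{\Kbar})\to\mu(k)$ defining $L$ is determined by its local monodromies, because $S_{\Kbar}$ is simply connected. These are $\GG_K$-equivariant by construction, so the character is $\GG_K$-invariant. It therefore extends to $\pi_1(U_K)$, trivially on the section given by $u$. From now on $L$ denotes this extension.

\subsection{Galois representations}

Spread $U$, $u$, and $L$ out over a dense open subset $B_0$ of the parameter space. Now let $V$ denote Betti cohomology with coefficients in $k$. The topological monodromy group $\Gamma\subset\GL(V)$ of $B_0(\C)$ is finitely generated and preserves a lattice. By Lemma~\ref{L:27} and Poincar\'e duality, it preserves a nondegenerate Hermitian form $h$. Its determinants are units of absolute value $1$ under every embedding, so they lie in $\mu(k)$.

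Let $\bG$ be the identity component of the Zariski closure of $\Gamma$ in the unitary group $\mathrm U(V,h)$ over $k^+$. By Theorems \ref{T:E6} and~\ref{T:F4}, $\bG$ is simply connected of type $E_6$ or $F_4$.

Let $v$ be a finite place of $k^+$. The \'etale cohomology $\HH^2_c(U_{\Kbar},L\otimes_{k^+}k^+_v)(1)$ gives a continuous representation
\[
\rho_v\colon\GG_K\longrightarrow\mathrm U(V,h)(k_v^+).
\]
The Tate twist makes the duality pairing invariant. The image of $\GG_{K\Qbar}$ is the closure of $\Gamma$, so the image of $\GG_K$ normalizes $\bG$.

\begin{lemma}\label{L:into G}
There are a finitely generated subgroup $\Gamma'\subset\bG(k^+)$ containing $\Gamma\cap\bG(k^+)$ and, for each $v$, a continuous homomorphism $\rho_v'\colon\GG_K\to\bG(k_v^+)$ such that $\rho'_v(\GG_{K\Qbar})$ is the closure of $\Gamma'$.
\end{lemma}

\begin{proof}
In the $F_4$ case, $\bG$ is its own automorphism group. Take the actions of $\Gamma$ and $\GG_K$ on $\bG$ by conjugation.

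In the $E_6$ case, $\bG$ fixes a cubic form on $V$, unique up to $k^\times$, and $\bG$ is its full stabilizer in $\mathrm U(V,h)$. The normalizer of $\bG$ multiplies this form by a character $\nu$, with $\nu^9=\det$. In particular $\nu(\Gamma)\subseteq\mu(k)$. We claim that $\nu\circ\rho_v$ takes values in $\mu(k)$ at each place of $k$ above $v$.

First, it has finite order. Some power of $\det\rho_v$ is geometrically trivial, so it is a character of $\GG_\Q$. Specializing at a point of $B_0(\Q)$ shows that this character is Hodge--Tate, and hence is a power of the cyclotomic character times a character of finite order. By Lemma~\ref{L:27} it is pure of weight $0$, so the power is trivial.

Next, spread the family out over a scheme of finite type over $\Z$. By the trace formula and Lemma~\ref{L:27}, the characteristic polynomials of Frobenius elements have coefficients in $k$. In the representation $\bigwedge^3V$ of $E_6$, the weight $0$ has multiplicity $45$, and all other weights have multiplicity at most $15$. So for $g$ in a dense open subset of any coset of $\bG$ in its normalizer, $\nu(g)$ is the unique eigenvalue of $g$ of multiplicity $45$ on $\bigwedge^3V$. The kernel of $\nu\circ\rho_v$ has Zariski dense image in $\bG$. By Chebotarev's theorem, each of its finitely many cosets therefore contains a Frobenius element of this kind. The value of $\nu$ on that element lies in $k$, which proves the claim.

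Since $3\nmid n$, there is an integer $e$ with $3e\equiv1\pmod{|\mu(k)|}$. The map $g\mapsto\nu(g)^{-e}g$ sends both $\Gamma$ and $\rho_v(\GG_K)$ into $\bG$. It gives $\Gamma'$ and $\rho_v'$.
\end{proof}

\subsection{Verification of Galois groups}

For all but finitely many $v$, the group $\bG$ has a reductive model over the valuation ring $\calO_v$ of $k_v^+$, obtained by spreading out. Then $\bG(\calO_v)$ is a maximal compact subgroup of $\bG(k_v^+)$.

\begin{theorem}\label{T:padic}
For all but finitely many $v$, we have $\rho_v'(\GG_{K\Qbar})=\rho_v'(\GG_K)=\bG(\calO_v)$.
\end{theorem}

\begin{proof}
Over $\C$, the group $\Res_{k^+/\Q}\bG$ is a product of almost simple groups indexed by the embeddings of $k^+$. By Theorem~\ref{T:E6} and Proposition~\ref{P:indepE6}, or by Theorem~\ref{T:F4}, the Zariski closure of $\Gamma'$ surjects onto each factor and each pair of factors. So $\Gamma'$ is Zariski dense in $\Res_{k^+/\Q}\bG$.

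We apply the strong approximation theorem of Weisfeiler and Nori \cite{Weisfeiler,Nori}: if $\mathbf H$ is a simply connected semisimple group over $\Q$, then a finitely generated Zariski dense subgroup of $\mathbf H(\Q)$ has closure $\mathbf H(\Z_p)$ for all but finitely many $p$. It gives $\rho_v'(\GG_{K\Qbar})=\bG(\calO_v)$ for almost all $v$. The group $\rho_v'(\GG_K)$ is compact and contains this maximal compact subgroup, so the two are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:regular}]
Let $v$ lie above a large prime $p$. Its residue field is $\F_q$. By Theorem~\ref{T:padic}, the reduction of $\rho_v'$ cuts out a Galois extension of $K$ with group $\bG(\F_q)$ in which $\Q$ is algebraically closed. Since $K$ is purely transcendental over $\Q$, restriction to a general line gives such an extension of $\Q(t)$, by Bertini's theorem.

In the $F_4$ case, $\bG(\F_q)=F_4(q)$. In the $E_6$ case, $\bG$ lies in a unitary group for $k/k^+$. So $\GG_{k^+}$ interchanges the representation $V$ and its dual through the quadratic character of $k/k^+$, and it acts on the Dynkin diagram through the same character. Hence the reduction of $\bG$ at $v$ is split exactly when $v$ splits in $k$, that is, when $q\equiv1\pmod n$. Thus $\bG(\F_q)$ is the simply connected version of $E_6(q)$ in that case and of ${}^2E_6(q)$ otherwise. The simple groups are their quotients by the center.
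\end{proof}

\end{document}
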